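# Hypertranscendence and nonlinear Mahler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of linear difference equations over the projective line, or over an elliptic curve with respect to an isogeny, are known to be hypertranscendental up to explicit exceptions. We remove the assumption of linearity for the Mahler operator $\phi f(z)=f(z^q)$. If a vector of Laurent series satisfies $f(z^q)=R(z,f(z))$, where $R$ is a rational map of any degree in any number of variables, then each of its coordinates is rational or hypertranscendental. The proof replaces Picard–Vessiot theory by $p$-adic analysis and a study of fundamental groups. Along the way we show that an algebraic vector field whose $p$-adic trajectories are meromorphic on a disc of fixed radius has an algebraic flow.

## 1. Introduction

Hölder's theorem on the Gamma function was the first instance of a general principle: a solution of a difference equation should satisfy no algebraic differential equation, unless it is of a very special kind. For *linear* difference equations this principle is now well established. Adamczewski, Dreyfus and Hardouin [ADH] proved it over $\mathbb C(z)$ for shifts, $q$-difference operators and Mahler operators, after partial results such as [Béz, DHR, SS]. De Shalit, Hardouin and Roques [dSHR] proved it for an isogeny of an elliptic curve. Both proofs rest on the parametrized Galois theory of linear equations [HS].

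Much less is known about *nonlinear* equations, although Mahler's method was devised for them [Mah]. The classical theorems of Ritt [Ritt] and of Becker and Bergweiler [BB] concern a single autonomous equation of order one. In this paper we treat nonlinear Mahler systems of arbitrary size and degree.

Fix an integer $q\ge2$ and put
$$\phi f(z)=f(z^q),\qquad \delta=z\frac d{dz},\qquad\text{so that}\qquad \delta\circ\phi=q\,\phi\circ\delta .$$
A series is *$\delta$-algebraic* if it satisfies a non-zero polynomial differential equation over $\mathbb C(z)$, and *hypertranscendental* otherwise.

**Theorem** (Theorem 19). *Let $f_1,\dots,f_n\in\mathbb C((z))$ satisfy*
$$f_i(z^q)=R_i(z,f_1(z),\dots,f_n(z))\qquad(1\le i\le n),$$
*where the $R_i$ are rational functions. Then every element of $\mathbb C(z,f_1,\dots,f_n)$ either belongs to $\mathbb C(z)$ or is hypertranscendental.*

For linear $R_i$ this is the Mahler case of [ADH], which our proof does not use. The theorem applies to every equation $\phi^nf=R(z,f,\dots,\phi^{n-1}f)$. For example, if $d\ge3$, the series in $z\mathbb Z[[z]]$ defined by $f(z)=z+f(z^2)^d+f(z^4)$ is hypertranscendental. Indeed, if it were rational it would have a pole at $z=1$, which the equation forbids. The $R_i$ cannot be allowed to be algebraic functions, as the modular invariant $j$ shows.

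The main intermediate result involves no difference equation. For an element $g$ of a differential field $(E,\partial)$, let $Tg=\sum\partial^jg\,t^j/j!$ be its expansion along the flow of $\partial$.

**Theorem** (Theorems 9 and 11). *Let $E$ be a finitely generated field over $\overline{\mathbb Q}_p$, with a $\overline{\mathbb Q}_p$-derivation.*

1. *If, at one Gauss point of $E$, all the $Tg$ are meromorphic on the whole line, then they are rational in $t$.*
2. *If, at all Gauss points of $E$, all the $Tg$ are meromorphic on a disc of fixed radius, then they are algebraic over $E\cdot\overline{\mathbb Q}_p((t))$.*

The first statement is a non-archimedean counterpart of Brunella's work on the positivity of foliations by curves [Bru].

The proof of the Main Theorem runs as follows. At a prime $p$ dividing $q$, the operator $\phi$ contracts the flow of $\delta$. As in Dwork's Frobenius argument, this enlarges radii of meromorphy near the given solution. An analogue of Siu's theorem on Lelong numbers [Siu] propagates the gain to all solutions (§§2–3). With the criterion above (§4), this settles the case of invertible systems (§5). In general the system defines an étale self-covering in codimension one. We study it using theorems of Glöckner–Willis and Cadorel–Deng–Yamanoi (§6), and show that it splits over $p$-adic discs of fixed radius (§7).

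Two results on valuations are deferred to the appendices. They are weak substitutes for the reduction of singularities of vector fields (see [GHX, Appendix C]), which we do not use.

Our method needs $\phi$ to rescale $\delta$. It does not settle the nonlinear problem for the operator $f(z)\mapsto f(qz)$ of [dSHR], which commutes with $\delta$.

## 2. Radii of meromorphy

### 2.1. Gauss points

Fix a prime $p\mid q$ and a field isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. We write $|\cdot|$ for the resulting absolute value, with $|p|=1/p$. The usual topology of $\mathbb C$ appears only in §6.

A *function field* is a finitely generated extension $E$ of $\mathbb C$. A *point* of $E$ is an absolute value $x$ extending $|\cdot|$, and $E_x$ denotes the completion. It is a *Gauss point* if its residue field has transcendence degree $\operatorname{tr.deg}E/\mathbb C$. Equivalently, it extends the Gauss norm attached to some transcendence basis. Gauss points restrict to Gauss points on subfields.

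Let $A$ be a finitely generated $\mathbb C$-domain with fixed generators. Let $\deg a$ be the least $d\ge1$ such that $a$ is a polynomial of degree $\le d$ in them. Consider the multiplicative seminorms $y$ on $A$ that extend $|\cdot|$ and are bounded by a given $B$ on the generators. By Noether normalization there is a finite set $\Sigma$ of Gauss points, depending only on $B$, such that
$$|a|_y\le\max_{x\in\Sigma}|a|_x.\tag{2.1}$$
Moreover, for any one Gauss point $x$ there is $C=C(x,B)$ such that
$$|a|_y\le C^{\deg a}|a|_x.\tag{2.2}$$
By (2.1) it suffices to compare two Gauss points. This is Izumi's inequality [Rees], applied to the cone over a normal projective $p$-adic model on which both are components of the special fibre.

### 2.2. Hadamard's formula

Let $F=\sum a_jt^j$ have positive radius of convergence over a complete non-archimedean field. Let $R_j$ be the radius of the largest open disc on which $F$ is meromorphic with at most $j$ poles. The *radius of meromorphy* of $F$ is $\lim R_j$. Put
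$$D_{M,N}(F)=\det(a_{M+i-j})_{1\le i,j\le N}.$$

**Lemma 1** (Hadamard [Had]). $\limsup_M|D_{M,N}(F)|^{1/M}=(R_0\cdots R_{N-1})^{-1}$.

*Proof.* We recall why the classical proof applies. Suppose first that $R_0=\dots=R_{N-1}$, say equal to $1$. The limsup is at most $1$. Suppose it is smaller, with $N\ge2$ minimal, and put $u_M=D_{M,N-1}$. Sylvester's identity gives
$$|u_M^2-u_{M-1}u_{M+1}|=|D_{M,N}D_{M,N-2}|\le\theta^M$$
for large $M$, with $\theta<1$. So $\log|u_M|$ is affine in $M$ as long as $|u_M|^2>\theta^M$. Since $\limsup|u_M|^{1/M}=1$, it is eventually constant.

Let $Q_M$ be the polynomial of degree $<N$ with $Q_M(0)=1$ such that $Q_MF$ has no terms of degrees $M+1,\dots,M+N-1$. The next coefficient is $\pm D_{M+1,N}/u_M$. By Cramer's rule, $Q_M$ therefore converges geometrically to some $Q$, and $QF$ has radius of convergence $>1$. This contradicts $R_{N-1}=1$.

In general let $R=R_{N-1}$, and let $Q$, of degree $n$, be the denominator of $F$ on $|t|<R$. Row and column operations given by $Q$ put the matrix in block form. The $n\times n$ block has determinant of size $(R_0\cdots R_{n-1})^{-M}$ and inverse $O(R'^M)$ with $R'<R$. The other blocks are at most $R^{-M+o(M)}$, and the last one is a Toeplitz matrix of $Q^2F$. Taking the Schur complement reduces us to the first case for $Q^2F$. If $R=\infty$, apply these upper bounds with arbitrarily large radii. ∎

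### 2.3. The radius of meromorphy of a flow

Let $E$ be a function field with a $\mathbb C$-derivation $\partial$. The Taylor map $T:E\to E[[t]]$ is a differential homomorphism. For an absolute value $x$ on $E$, let $\rho(g,x)$ be the radius of meromorphy of $Tg$ over $E_x$. The elements with $\rho(g,x)\ge r$ form a differential subfield.

We use the classical bigradient formula. For power series $\mathbf a,\mathbf b$,
$$\mathbf b(0)^{M+N}D_{M,N}(\mathbf a/\mathbf b)\tag{2.3}$$
is a polynomial in their coefficients, homogeneous of degree $M+N$ and isobaric of weight $MN$.

Choose a smooth, finitely generated, $\partial$-stable algebra $\mathcal R$ with fraction field $E$. For $g=a/b$ with $a,b\in\mathcal R$, put $S_{M,N}=b^{M+N}D_{M,N}(Tg)\in\mathcal R$. Then
$$\deg S_{M,N}\le\theta MN+O_g(M+N),\qquad \frac1{\rho(g,x)}=\lim_N\limsup_M|S_{M,N}|_x^{1/MN},\tag{2.4}$$
where *$\theta$ does not depend on $g$*. By (2.1), a bound $\rho(g,x)\ge\varepsilon$ that holds at all Gauss points holds at all points.

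### 2.4. A propagation lemma

Put $X=\operatorname{Spec}\mathcal R$. We say that a point $x$ is *within $\varepsilon$* of $\xi\in X(\mathbb C)$ if $|a-a(\xi)|_x\le\varepsilon$ for the generators $a$ of $\mathcal R$.

**Lemma 2.** *Let $Z\subset X(\mathbb C)$ be Zariski dense, $y$ a point of $E$, and $\eta>0$. There are $\xi_1,\dots,\xi_m\in Z$ and $C>0$ with the following property. For every small $\varepsilon\in|\mathbb C^\times|$ there are points $x_i$ within $C\varepsilon$ of $\xi_i$ such that*
$$|a|_y\le(C\varepsilon^{-\eta})^{\deg a}\max_i|a|_{x_i}\qquad(a\in\mathcal R).$$

*Proof.* Take a finite map $u:X\to\mathbb A^n$, where $n=\dim X$. Its norm satisfies $\deg N_u(a)\le C_0\deg a$. Let $s$ be large, $m=s^n$ and $d=ns$.

The $n$ polynomials $(u_j+1)^{d-s}\prod_{l=1}^s(u_j-l)$ vanish transversally on the grid $\{1,\dots,s\}^n$ and have no common zero at infinity. The grid imposes independent conditions in degree $d$. Hence polynomials $P_1,\dots,P_n$ of degree $d$ with the same two properties exist for a general $m$-tuple of points. We may therefore choose $\xi_i\in Z$ and $P$ so that the finite map $\pi=P\circ u$ sends every $\xi_i$ to $0$ and is étale there. We have $\deg N_\pi(a)\le C_0d^{n-1}\deg a$.

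For the Gauss norms of radii $\varepsilon$ and $1$ on $\mathbb A^n$, it follows that
$$\|N_\pi a\|_\varepsilon\ge\varepsilon^{C_0d^{n-1}\deg a}\|N_\pi a\|_1 .$$
Each of these norms is a product of $\deg\pi$ absolute values of $a$. For small $\varepsilon$, the local inverses of $\pi$ at the $\xi_i$ contribute factors $|a|_{x_i}$ on the left. Compare all other factors, on both sides, with a fixed Gauss point $x$ by (2.2). This gives
$$\prod_i|a|_{x_i}\ge C^{-\deg a}\,\varepsilon^{C_0d^{n-1}\deg a}\,|a|_x^m .$$
Take $s$ so large that $C_0d^{n-1}/m\le\eta$, and apply (2.2) to $y$. ∎

## 3. Mahler systems near the origin

### 3.1. Admissible fields

The operator $\phi$ is an automorphism of the field $\mathcal P$ of Puiseux series. We call a function field $L\subset\mathcal P$ *admissible* if it contains $z$ and is stable under $\phi$ and $\delta$. Our aim is to show that admissible fields are algebraic over $\mathbb C(z)$. The next two lemmas are close to results of [Béz] and [SS].

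**Lemma 3.** *If $g\in\mathcal P$ and $\mathbb C(z,g,\phi g,\dots)$ has finite transcendence degree, then $g$ converges $p$-adically on a punctured disc.*

*Proof.* We may assume that $g\in\mathbb C((z))$. Let $Q(z,g,\dots,\phi^rg)=0$ be an irreducible relation with $r$ minimal. It involves $g$ itself, so the corresponding partial derivative does not vanish at $(g,\dots,\phi^rg)$.

Write $g=g_N+z^Nu$, with $g_N$ a Laurent polynomial, $u\in z\mathbb C[[z]]$ and $N$ large. The relation becomes $u=zP(z,u,\dots,\phi^ru)$ for a polynomial $P$. The coefficient of $z^m$ in $u$ is then a polynomial over $\mathbb Z$, of degree $\le m$, in the coefficients of $P$. ∎

Let $f=(f_1,\dots,f_n)$ be a transcendence basis of an admissible field $L$ over $\mathbb C(z)$. For $h\in L$ put
$$h^\sharp(z,u)=\sum_\beta\frac{\partial_f^\beta h}{\beta!}\,u^\beta\in\mathcal P[[u]].$$
A perturbation $f+u$ satisfies the differential equations of $f$ when
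$$\delta u=(\delta f)^\sharp(z,u)-\delta f=Bu+O(u^2).\tag{3.1}$$

**Lemma 4.** *The system $\delta u=Bu$ has a fundamental matrix $Uz^{\mathfrak n}$, where $\mathfrak n$ is nilpotent and $U\in\mathrm{GL}_n(\mathcal P)$ is $p$-adically convergent.*

*Proof.* The Jacobian $A=\partial(\phi f)/\partial f$ is invertible and satisfies $\delta A+AB=q\phi(B)A$. So the system is gauge equivalent to its pull-back under $z\mapsto z^q$. Its finite set of exponential factors is stable under $\phi$, and its finite set of exponents in $\mathbb C/\mathbb Q$ is stable under multiplication by $q$. Both sets are therefore trivial, which gives $U$ and $\mathfrak n$. Finally, $\phi(U)=AUC$ for a constant matrix $C$, and Lemma 3 applies. ∎

We also need an elementary estimate. Let $v$ be the valuation with $v(p)=1$.

**Lemma 5.** *Let $G(\zeta,c)$ be a vector of restricted power series with integral coefficients. The solution of $dc/d\zeta=p^JG(\zeta,c)$ is analytic and bounded by $1$, jointly in $\zeta$ and the initial value $c_0$, for $|c_0|\le1$ and $v(\zeta)>1/((p-1)p^J)$.*

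*Proof.* Write $c=\sum c_m\zeta^m$ and $e(m)=v(\lfloor m/p^J\rfloor!)$. Then $mc_m/p^J$ is an integral combination of products $c_{m_1}\cdots c_{m_l}$ with $\sum m_i\le m-1$. The function $e$ is superadditive, and $v(m)-J\le e(m)-e(m-1)$. By induction, $v(c_m)\ge-e(m)\ge-m/((p-1)p^J)$. ∎

### 3.2. The operator $\phi$ enlarges radii

**Proposition 6.** *If $L$ is admissible, $g\in L$ and $y$ is any point of $L$, then $\rho(\phi^kg,y)\to\infty$ as $k\to\infty$.*

*Proof.* Adjoining a root of $z$ and renaming it, we may assume that $L$ and the entries of $U$ lie in $\mathbb C((z))$. Take $\mathcal R$ as in §2.3, étale over $\mathbb C[z^{\pm1},f]$.

Choose $r<r'$ in $|\mathbb C^\times|$ such that the elements of $\mathcal R$ and the entries of $U^{\pm1}$ converge for $0<|z|<r'$. Evaluation at $z_0$, for $|z_0|=r$, defines a Zariski dense set of points $\gamma(z_0)\in X(\mathbb C)$. By the implicit function theorem, the $h^\sharp$ with $h\in\mathcal R$ converge on a fixed tube $\{|z|=r,\ |u|\le\varepsilon_0\}$.

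Fix $r_0\in|\mathbb C^\times|$ with $p^{-p/(p-1)}<r_0<p^{-1/(p-1)}$. We claim that there is $C_1$ such that, for all $k\ge1$,
$$\rho(\phi^kg,x)\ge r_0p^k\quad\text{whenever $x$ is within $C_1^{-k}$ of some $\gamma(z_0)$.}\tag{3.2}$$
Granting this, Lemma 2 and (2.4) give $1/\rho(\phi^kg,y)\le C_\eta C_1^{k\eta\theta}p^{-k}$. This tends to $0$ if $\eta$ is small.

*Step 1: continuation of nearby solutions.* We work over $\mathbb K=L_x$. Let $z_1\in\mathbb K$ be the value of $z$ at $x$, and put
$$\ell=\log(z/z_1),\qquad V=U(z)e^{\mathfrak n\ell},\qquad \Delta_k=\{|z/z_1-1|\le r_0^{1/p^k}\}.$$
The map $\ell$ identifies $\Delta_k/\mu_{p^k}$ with the closed disc of radius $r_0p^k$. In particular, $V^{\pm1}$ is bounded by $C^k$ on $\Delta_{k+1}$.

The substitution $u=Vc$ removes the linear term of (3.1). Rescale $\Delta_{k+1}$ to the unit disc, and rescale $c$ by an element of size $C_2^{-k}$, with $C_2$ large. The equation then has the form of Lemma 5 with $J=k+1$. So (3.1) has a solution $Y(z,c_0)$, with $Y(z_1,c_0)=V(z_1)c_0$, which is analytic on $\Delta_k\times\{|c_0|\le C_2^{-k}\}$.

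For $C_1$ large, $x$ corresponds to one of these initial values. For this value and $h\in\mathcal R$, the series $Th$ is obtained by putting $z=z_1e^t$ in $h(Y):=h^\sharp(z,Y)$.

*Step 2: invariance under $\mu_{p^k}$.* Expand $Y$ in powers of $c_0$. Its coefficients are obtained by successive integrations. They therefore lie in $\mathcal O[\ell]$, where $\mathcal O\subset\mathbb K((z))$ is the ring of series converging for $0<|z|<r'$.

Extend $\phi$ by letting it fix $\mathbb K$ and $c_0$ and send $\ell$ to $q\ell$. The map
$$h\longmapsto\phi^{-k}\big((\phi^kh)(Y)\big)\in\mathbb K((z^{1/q^k}))[\ell][[c_0]]$$
is a differential $\mathbb C(z)$-homomorphism on $L$, equal to the inclusion modulo $c_0$. It is thus given by a formal solution of (3.1). Two formal solutions that agree to some order in $c_0$ differ at the next order by $V$ times a constant vector. Hence this solution is $Y(z,N(c_0))$ for a formal series $N$ with constant coefficients.

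It follows that $(\phi^kg)(Y)$ has coefficients in $\mathbb K((z^{q^k}))[\ell]$. Write $\phi^kg=a/b$ with $a,b\in\mathcal R$. For $\omega\in\mu_{p^k}$ we have $\log\omega=0$, so
$$a(Y)(\omega z)\,b(Y)(z)=a(Y)(z)\,b(Y)(\omega z).$$
This holds coefficientwise in $c_0$, hence on the whole domain of Step 1. Specializing $c_0$, we see that $T(\phi^kg)$ is meromorphic on $\Delta_k/\mu_{p^k}$. This proves (3.2). ∎

## 4. A $p$-adic criterion for algebraic flows

### 4.1. A technical result on valued differential fields

A derivation $D$ with values in a valued field is *monotone* if $|Da|\le|a|$ for all $a$. The following result, in which the valuation may have any rank, is proved in Appendix A.

**Proposition 7.** *Let $(\mathbb K_0,\partial)$ be a monotone valued differential field of residue characteristic $0$. Let $F$ be a differential subfield, finitely generated of transcendence degree $n$ over a field $k$ of constants. Assume that there are $n$ linearly independent $k$-derivations $F\to\mathbb K_0$ commuting with $\partial$. Then there is a monotone extension $\mathbb K$ of $\mathbb K_0$, with valuation ring $O$, such that every element of $F\cap O$ lies in a finitely generated $\partial$-stable subring of $O$.*

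Let $(E,\partial)$ be as in §2.3, with non-zero generators $g_1,\dots,g_l$. We apply the proposition in two situations:

- **(P)** $x$ is a Gauss point, and $r_i\to\infty$;
- **(D)** $x$ is the absolute value of a divisorial valuation of $E/\mathbb C$, and $r_i<1$.

In both we assume that $0<r_i<\rho(g_j,x)$ for all $i,j$. For $h\in E$, let $|h|_i$ be the Gauss norm of $Th$ at radius $r_i$.

Adjoin indeterminate constants to form $F=E(\varpi,\lambda_1,\dots,\lambda_l)$. Extend $|\cdot|_i$ to $F$ as the Gauss norm with $|\varpi|_i=r_i$ and $|\lambda_j|_i=|g_j|_i$. Put $\partial'=\varpi\partial$, with Taylor map $T'$. "Almost all $i$" refers to a fixed non-principal ultrafilter.

**Corollary 8.** *There is a finitely generated, normal, $\partial'$-stable $\mathbb C$-domain $A$ with $F\subset\operatorname{Frac}A$, containing the $(g_j/\lambda_j)^{\pm1}$, and also $\varpi$ in case (D), with the following property. For almost all $i$, the absolute value $|\cdot|_i$ extends to a multiplicative seminorm on $F[A]$ that is bounded by a fixed $B$ on the generators of $A$. In case (D) we may take $B=1$.*

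*Proof.* The map $T$ embeds $F$ in the field $\mathcal M_i$ of meromorphic functions on $|t|\le r_i$ over the completion of $E_x(\varpi,\lambda)$. The derivation $\varpi\,d/dt$ of $\mathcal M_i$ is monotone.

Let $\mathbb K_0$ be the ultraproduct of the $\mathcal M_i$. Take as its valuation ring the bounded sequences in case (P), and the sequences bounded by $1$ in case (D). In both cases the residue characteristic is $0$.

The $\mathbb C$-derivations of $E$ are bounded on $E_x$, so they act coefficientwise on $\mathcal M_i$ and commute with $d/dt$. Proposition 7 therefore gives a ring $A\subset O$. We may normalize it, since derivations extend to the normalization in characteristic $0$.

By model completeness of algebraically closed valued fields, there is an $F$-homomorphism from $F[A]$ to the ultraproduct of the $(\overline F,|\cdot|_i)$ that sends $A$ into the valuation ring. As $F[A]$ is finitely presented, Łoś's theorem gives the seminorms. ∎

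### 4.2. Entire flows

**Theorem 9.** *If $x$ is a Gauss point and $\rho(g,x)=\infty$ for all $g\in E$, then every $Tg$ is rational in $t$.*

*Proof.* Suppose that $Tg$ is not rational. By Kronecker's criterion, $H_N=D_{N,N}(Tg)\in E$ is non-zero for infinitely many $N$.

Apply Corollary 8 in case (P), with $g_1=g$. The element $\varpi^{N^2}\lambda_1^{-N}H_N=D_{N,N}(T'(g/\lambda_1))$ lies in $A$ and has degree $O(N^2)$. Use (2.2) with a Gauss point of $\operatorname{Frac}A$ that extends $x$ and has $|\varpi|=|\lambda_1|=1$. For almost all $i$ and all $N$ we get
$$r_i^{N^2}|g|_i^{-N}|H_N|_i\le C^{N^2}|H_N|_x,$$
with $C$ independent of $i$ and $N$.

On the other hand, write $Tg=\mathbf a/\mathbf b$ with $\mathbf a,\mathbf b$ holomorphic on $|t|\le r_i$ and $\mathbf b(0)=1$. By (2.3), $\mathbf b^{2N}T(H_N)$ is holomorphic on this disc. Evaluating it at $0$ gives
$$|H_N|_x\le|\mathbf b|_i^{2N}|H_N|_i.$$
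Letting $N\to\infty$, we obtain $r_i\le C$, a contradiction. ∎

### 4.3. Flows with a uniform radius

In this subsection we assume that there is $\varepsilon>0$ such that
$$\rho(g,x)\ge\varepsilon\quad\text{for all $g\in E$ and all Gauss points $x$.}\tag{4.1}$$
By §2.3, the same bound holds at all points.

**Lemma 10.** *Let $\nu$ be a divisorial valuation of $E/\mathbb C$ and $g\in E^\times$. There is $Q\in E_\nu[t]$ with $Q(0)=1$ such that $Q\cdot Tg$ has $\nu$-adically bounded coefficients.*

*Proof.* Take generators with $g_1=g$. Let $r_*>0$ be the minimum of $1$ and the $\rho(g_j,\nu)$. Apply Corollary 8 in case (D), with $r_i$ increasing strictly to $r_*$.

Let $h$ be one of the $(g_j/\lambda_j)^{\pm1}$, and let $\mathfrak p$ be a minimal prime over $\varpi A$. It is $\partial'$-stable. We claim that there is $c>0$ such that, for all large $N$,
$$\operatorname{ord}_{\mathfrak p}D_{M,N}(T'h)\ge cM\qquad(M\gg0).\tag{4.2}$$

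*Step 1: expansion along an arc.* Let $A\to\kappa[[s]]$, $a\mapsto\sum a_ms^m$, be the generic arc centred on the divisor $\mathfrak p$. Thus $\kappa$ is obtained from $\operatorname{Frac}(A/\mathfrak p)$ by adjoining, as indeterminates, the higher coefficients of a system of étale coordinates. The derivation extends to $\kappa$ by $\partial'(a_m)=(\partial'a)_m$.

Choose a Gauss point of $\operatorname{Frac}(A/\mathfrak p)$ and extend it to $\kappa$ by the Gauss norm. The arc converges for small $|s|$, so each small $\sigma$ defines a point $|\cdot|_\sigma$ of $\operatorname{Frac}A$.

Along the arc, $T'h$ becomes
$$y=\sum_m s^my_m(t),\qquad y_m=T'(h_m).$$
For $|\cdot|_\sigma$, its radius of meromorphy is at least $\varepsilon/|\varpi|_\sigma$, which tends to $\infty$ as $\sigma\to0$. The same holds for $\partial_s^my$, since $\partial_s$ is bounded. Setting $s=0$ does not increase the determinants $D_{M,N}$. By Lemma 1, $y_m$ therefore has infinite radius of meromorphy. Theorem 9, applied to the differential function field generated by $h_m$, gives $y_m\in\kappa(t)$.

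*Step 2: the poles of the $y_m$.* The series $y$ satisfies an algebraic differential equation in $t$ whose linearization at $y$ is non-zero. Let $\mathscr L_0\in\kappa(t)[d/dt]$ be the coefficient of the lowest power of $s$ in this linearization. Writing $y=\sum_{m\le J}s^my_m+s^Jw$ with $J$ large, we obtain
$$\mathscr L_0w=s\,G(s,w,w',\dots),$$
where $G$ is a polynomial over $\kappa(t)$. So the poles of all the $y_m$ lie in one finite set $\Pi$.

At any point, including $\infty$, inverting $\mathscr L_0$ raises the order of a pole by a bounded amount. By induction, $y_m$ has degree at most $Cm$ at infinity for $m\ge1$. Consequently, for $M\ge N+C(m+1)$, the coefficient of $s^m$ in $D_{M,N}(y)$ is an exponential polynomial in $M$. Its bases have absolute value at least $\tau^{-N}$, where $\tau\ge1$ bounds the finite points of $\Pi$.

Choose $\sigma$ with $\varepsilon/|\varpi|_\sigma>\tau$. For large $N$, Lemma 1 gives $\limsup_M|D_{M,N}(y)|_\sigma^{1/M}<\tau^{-N}$. A non-zero exponential polynomial cannot decay faster than its largest base. So these coefficients vanish, which proves (4.2).

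*Step 3: conclusion.* Since $A$ is normal, (4.2) gives $N$ and $c'>0$ such that $D_{M,N}(T'h)\in\varpi^{\lfloor c'M\rfloor}A$ for large $M$ and each of our $h$. Fix $i$ as in Corollary 8. By Lemma 1, over the completion of $(F,|\cdot|_i)$ the series $T'h$ is meromorphic with fewer than $N$ poles on $|t|<r_i^{-c'/N}$.

This series is $Th(t_0+\varpi t)$, where $t_0$ is the generic point of radius $r_i$. The radii $R_j$ are unchanged by extension of the valued field, again by Lemma 1. Hence, over $E_\nu$, each $Tg_j^{\pm1}$ is meromorphic with fewer than $N$ poles on $|t|<r_i^{1-c'/N}$.

Letting $i\to\infty$ shows that $r_*=1$, and that $Tg$ has finitely many zeros and poles in the open unit disc. It is thus the product of a rational function and an invertible holomorphic function, and the latter is bounded. ∎

**Theorem 11.** *If (4.1) holds, then $T(E)$ is algebraic over the subfield $E\cdot\mathbb C((t))$ of $E((t))$.*

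*Proof.* Let $n=\operatorname{tr.deg}E$, and let $V_d\subset\mathcal R$ be the space of elements of degree $\le d$. Let $W_d\subset\mathcal R((t))$ be the $\mathbb C((t))$-span of $V_d\cdot T(V_d)$.

Apply Lemma 10 to the generators of $\mathcal R$ and to the divisors at infinity of a normal compactification of $X$. Multiplication by $Q^d$ does not change the lowest coefficient of a series. So the lowest coefficient of any non-zero element of $W_d$ has poles of order $O(d)$ along these divisors, and lies in a $\mathbb C$-space of dimension $O(d^n)$.

The lattice $W_d\cap\mathcal R[[t]]$ is free of rank $\dim W_d$, and its reduction modulo $t$ embeds in this space. Hence $\dim W_d=O(d^n)$. The $\mathbb C((t))$-algebra generated by $\mathcal R$ and $T(\mathcal R)$ therefore has dimension at most $n$, which is already the dimension of the algebra generated by $\mathcal R$. ∎

## 5. The Main Theorem in the invertible case

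**Lemma 12.** *Let $S$ be a connected commutative algebraic group over $\mathbb C$ and $w\in S(\mathcal P)$. If $w^*\omega\in\mathbb C\,dz/z$ for every invariant $1$-form $\omega$, then $w=w_0\cdot\lambda(z^{1/N})$ for some $w_0\in S(\mathbb C)$ and some homomorphism $\lambda:\mathbb G_m\to S$.*

*Proof.* The image of $w$ in the abelian quotient of $S$ is regular at $z=0$. The invariant forms of that quotient therefore pull back to $0$, and the image is constant. After a translation, $w$ lies in $\mathbb G_a^r\times\mathbb G_m^s$. In $\mathcal P$, the equation $\delta y=c$ has only constant solutions, and $\delta y=cy$ only monomial ones. ∎

**Corollary 13.** *An admissible field $L$ satisfying (4.1) is algebraic over $\mathbb C(z)$.*

*Proof.* Consider the differential field $(L((t)),d/dt)$, whose field of constants is $L$. Its subfield $T(L)\simeq L$ is algebraically independent from $\mathbb C((t))$ over $\mathbb C$, because $T$ extends to a $\mathbb C((t))$-automorphism of $L((t))$. By Theorem 11, it is algebraic over $\mathbb C((t))$ and the constants. In other words, $L$ is almost internal to the constants.

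Since $L^\delta=\mathbb C$, the binding group theorem shows that $L$ is algebraic over a strongly normal extension of $\mathbb C$. Such an extension is generated by a point with constant logarithmic derivative on a commutative algebraic group; see [Kol, Ch. VI] and [JM]. Lemma 12 concludes the proof. ∎

Suppose that $L=\mathbb C(z)\cdot\phi L$, as happens for invertible systems. Then $L=\mathbb C(z)\cdot\phi^kL$ for all $k$. Since $Tz=ze^t$, Proposition 6 gives (4.1) with $\varepsilon=p^{-1/(p-1)}$. So $L$ is algebraic over $\mathbb C(z)$. The next two sections establish (4.1) for every admissible field.

## 6. The fundamental group of an admissible field

### 6.1. Transverse valuations

Let $(E,\partial)$ be a differential function field with $\partial\ne0$. A divisorial valuation is *transverse* if the corresponding divisor is not invariant under the foliation defined by $\partial$. It is *good* if $\partial O_\nu\subset O_\nu$ and $\partial\mathfrak m_\nu\not\subset\mathfrak m_\nu$.

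In a finite extension, a valuation is transverse if and only if its restriction is. It is good if and only if it is unramified and its restriction is good. The following result is proved in Appendix B.

**Proposition 14.** *On any normal projective model of $E$, all but finitely many transverse valuations are divisors.*

In particular, only finitely many transverse valuations fail to be good.

Let $L$ be admissible. Since $L^\delta=\mathbb C$, each model has only finitely many invariant divisors, by the theorem of Jouanolou and Hrushovski (see [FM]). We can therefore choose a smooth projective model $\overline X$ on which all transverse valuations are divisors, and on which the divisors that are not good form a simple normal crossing divisor $D$. Put $X^\circ=\overline X\setminus D$. The good valuations are exactly the prime divisors of $X^\circ$.

**Lemma 15.** *A divisorial valuation $\nu$ of $L$ is good if and only if $\nu\circ\phi$ is good.*

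*Proof.* The map $\nu\mapsto\nu\circ\phi$ is surjective on the set of transverse valuations, taken up to equivalence, and it preserves the good ones. So the finite set of the remaining ones contains its own preimage. By surjectivity it equals its preimage. ∎

### 6.2. Linear representations

We use the following theorem [CDY, Theorem A]: *every complex linear representation of the fundamental group of a smooth quasi-projective variety that is special in the sense of Campana has virtually nilpotent image.*

**Proposition 16.** *The variety $X^\circ$ is special, and $z:X^\circ\to\mathbb G_m$ induces an isomorphism on $H_1(\cdot,\mathbb Q)$.*

*Proof.* A finite-dimensional $\phi$-stable subspace of $\mathcal P$ is contained in $\mathbb C$, as one sees from the order of the first non-constant term.

The space $W_m=H^0(\overline X,\Omega^1(\log D)^{\otimes m})$ is stable under $\phi$. Indeed, the pull-back of a logarithmic tensor is logarithmic along every divisor, and is regular along the good ones by Lemma 15.

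We claim that a $\mathbb C$-basis of $W_m$ is linearly independent over $L$. Take a basis $(\omega_i)$ in which $\phi$ is triangular, and suppose that $\omega_j=\sum_{i<j}y_i\omega_i$ with $j$ minimal. Applying $\phi$ shows that $1$ and the $y_i$ span a $\phi$-stable space. So the $y_i$ are constant, a contradiction.

If $X^\circ$ were not special, the pluricanonical forms of an orbifold base of general type would pull back to $\mathbb C$-independent, $L$-proportional elements of some $W_m$ [Cam]. Hence $X^\circ$ is special.

Finally, the functions $\omega(\delta)$ for $\omega\in W_1$ form a finite-dimensional $\phi$-stable space, so they are constant. By Lemma 12, the image of $X^\circ$ in its quasi-Albanese variety lies in a translate of a torus of dimension $\le1$. This image generates the quasi-Albanese variety, and $z$ is a non-constant unit on $X^\circ$. The second assertion follows. ∎

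### 6.3. The contraction group

Let $\mathcal L\subset\mathcal P$ be the maximal algebraic extension of $L$ that is unramified at the good valuations. By purity, $G=\operatorname{Gal}(\mathcal L/L)$ is the profinite completion of $\pi_1(X^\circ)$, so it is topologically finitely generated.

Lemma 15 gives $\phi\mathcal L=\mathcal L$. Thus $\alpha(g)=\phi^{-1}g\phi$ maps $G$ isomorphically onto an open subgroup, and $\alpha^{-k}G=\operatorname{Gal}(\mathcal L/\phi^kL)$.

Let $N_m$ be the intersection of the open subgroups of index $\le m$. It is open and normal, and $\alpha(N_m)\subset N_m$. As in [Reid], Fitting's lemma in the groups $G/N_m$ gives
$$G=\Gamma\rtimes G_+,\qquad\Gamma=\{g:\alpha^k(g)\to1\},\qquad G_+=\bigcap_k\alpha^kG .$$
The fixed field $L_m$ of $\Gamma N_m$ is admissible. Since $\alpha$ induces an automorphism of $G/\Gamma N_m$,
$$L_m=L\cdot\phi^jL_m\qquad(j\ge0).\tag{6.1}$$

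The group $\widehat\Gamma=\bigcup_k\alpha^{-k}\Gamma$ is totally disconnected and locally compact, and $\alpha$ is a contracting automorphism of it. By [GW, Theorems A and B],
$$\widehat\Gamma=\Gamma_{\rm tor}\times\Gamma_{\rm div},\qquad\Gamma_{\rm div}=\prod_\ell\Gamma_\ell .$$
The product is finite, and $\Gamma_\ell$ is a unipotent algebraic group over $\mathbb Q_\ell$. The torsion subgroup $\Gamma_{\rm tor}$ has a finite subnormal series of closed subgroups, each quotient being a restricted product of copies of one finite simple group.

**Proposition 17.** *There is $m_0$ such that every element of $\Gamma_{\rm div}$ fixing $z^{1/m_0}$ lies in $G$.*

*Proof.* The action on the roots of $z$ defines a continuous homomorphism $\chi$ from $\bigcup_k\alpha^{-k}G$ to the finite adèles, with $\chi\circ\alpha=q\chi$. It maps $\Gamma_\ell$ into $\mathbb Q_\ell$. It suffices to show that $\chi$ is injective on each $\Gamma_\ell$. For then it is a topological embedding on $\Gamma_{\rm div}$, in which $G\cap\Gamma_{\rm div}$ is open.

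The projection $\varrho:G\to\Gamma_\ell\rtimes\operatorname{Aut}(\Gamma_\ell)$ is an $\ell$-adic linear representation, injective on $G\cap\Gamma_\ell$. By Proposition 16 and [CDY], $\varrho(N_m)$ is nilpotent and torsion-free for large $m$.

The fixed field of $N_m$ is admissible, so the corresponding cover of $X^\circ$ has first Betti number $1$. A finitely generated torsion-free nilpotent group whose abelianization has rank $\le1$ is cyclic. So $\varrho|_{N_m}$ factors through the completion of $H_1/\text{torsion}$ of this cover, on which $\chi$ is injective.

Hence $\chi$ is injective on $N_m\cap\Gamma_\ell$. As $\alpha$ is contracting, it is injective on $\Gamma_\ell$. ∎

## 7. Conclusion of the proof

We use a theorem of Dwork and Robba [DR] (see also [Lüt]): *for every $d$ there is $c(d)>0$ such that a finite étale cover of degree $\le d$ of a closed disc of radius $r$, over a complete algebraically closed extension of $\mathbb Q_p$, splits over the concentric disc of radius $c(d)r$.*

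**Proposition 18.** *Every admissible field $L$ satisfies (4.1).*

*Proof.* Let $x$ be a Gauss point. Extend it to $\mathcal L$, and work over the completed algebraic closure of $L_x$. By Proposition 6 there is $k$ such that $T(\phi^kL)$ consists of meromorphic functions on the closed unit disc $\mathbb D$.

*Step 1: the monodromy homomorphism.* For $t_0\in\mathbb D$, consider the valuation $\operatorname{ord}_{t_0}\circ T$ on $\phi^kL$. If it is non-trivial, $t_0$ is algebraic over $L_x$. A basis $(D_j)$ of the $\mathbb C$-derivations of $L$ then acts on Laurent series in $t-t_0$, and the $(t-t_0)D_j\circ T$ are independent monotone derivations. By Lemma 21 below, the valuation is divisorial. It is good, since $d/dt$ preserves regular germs and lowers positive orders by one.

So every finite extension of $\phi^kL$ in $\mathcal L$ pulls back to an étale cover of $\mathbb D$, with a base point given by $T$. We obtain a continuous homomorphism
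$$\mu:\pi_1^{\rm alg}(\mathbb D,0)\to\alpha^{-k}G.$$
For $h\in\mathcal L$, the series $Th$ is meromorphic on a smaller concentric disc if and only if the monodromy of that disc fixes $h$.

*Step 2: its image lies in $\widehat\Gamma$.* By (6.1), $\phi^kL_m=\phi^kL\cdot\phi^{k+j}L_m$ for all $j$. Proposition 6, applied to $L_m$, shows that $T(\phi^kL_m)$ is meromorphic on $\mathbb D$. This holds for every $m$, so $\mu$ takes values in $\alpha^{-k}\Gamma\subset\Gamma_{\rm tor}\times\Gamma_{\rm div}$.

*Step 3: splitting.* A continuous homomorphism from the fundamental group of a disc to a product of copies of a finite group $H$ becomes trivial when the radius is multiplied by $c(|H|)$. Apply this successively to the quotients of the series of $\Gamma_{\rm tor}$. The first component of $\mu$ becomes trivial on a disc whose radius depends neither on $k$ nor on $x$.

Shrink this disc, again uniformly, so that $T(z^{1/m_0})=z^{1/m_0}e^{t/m_0}$ converges on it. By Proposition 17 its monodromy then lies in $G$, so it fixes $L$. ∎

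**Theorem 19** (Main Theorem). *Let $F\subset\mathbb C((z))$ be a finitely generated extension of $\mathbb C(z)$ with $\phi F\subset F$. Then every $\delta$-algebraic element of $F$ lies in $\mathbb C(z)$.*

*Proof.* The $\delta$-algebraic elements of $F$ form a $\phi$-stable subfield, which is finitely generated because $F$ is. The differential field $L$ that it generates is admissible. By Proposition 18 and Corollary 13, $L$ is finite over $\mathbb C(z)$.

The field $\phi L\subset\mathbb C((z^q))$ is linearly disjoint from $\mathbb C(z)$ over $\mathbb C(z^q)$. Comparing degrees gives $L=\mathbb C(z)\cdot\phi L$. The finite branch locus of $L$ in $\mathbb C^\times$ therefore equals its preimage under $z\mapsto z^q$, and is empty. So $L=\mathbb C(z^{1/m})$ for some $m$, and $m=1$ because $L\subset\mathbb C((z))$. ∎

## 8. Appendix A: Proof of Proposition 7

### 8.1. Monotone derivations

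Let $\mathbb K$ be an algebraically closed, spherically complete valued field of residue characteristic $0$, with valuation ring $O$ and maximal ideal $\mathfrak m$. The next lemma is in the spirit of Kaplansky's theory of immediate extensions.

**Lemma 20.** *(i) A monotone derivation from a subfield of $\mathbb K$ to $\mathbb K$ extends to a monotone derivation on any larger subfield.*

*(ii) Let $K\subset K'$ be subfields, with $K$ algebraically closed. For $y\in K'$ put*
$$I_y=\{c\in\mathbb K:\ |c|\le|y-a|\text{ for all }a\in K\}.$$
*Then $I_y$ is the set of values $Dy$, where $D:K'\to\mathbb K$ runs over the monotone $K$-derivations.*

*Proof.* Monotonicity passes to the henselization and to unramified extensions, which are étale. It also passes to totally ramified extensions, which are generated by radicals. So it passes to the algebraic closure.

Let $D$ be monotone on an algebraically closed field $K$, and let $y\notin K$. The balls with centre $Da$ and radius $|y-a|$, for $a\in K$, meet pairwise, so they have a common point. Any such point may be taken as $Dy$, since polynomials in $y$ split into linear factors. This proves (i). The case $D|_K=0$ gives (ii). ∎

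**Lemma 21.** *Let $E$ be a function field of transcendence degree $n$, with a real valuation that is trivial on $\mathbb C$. Suppose that $E$ has $n$ independent monotone $\mathbb C$-derivations with values in a valued extension. If $E$ lies in the completion of a valued field $E_0\supset\mathbb C$, then $\operatorname{tr.deg}E_0\ge n$. In particular, if the valuation is discrete, it is divisorial.*

*Proof.* By Lemma 20, the derivations extend monotonically to the completion of $E_0$. The extensions are continuous, so their restrictions to $E_0$ are independent. In the discrete case take $E_0=\kappa(s)$, where $\kappa((s))$ is the completion of $E$. ∎

### 8.2. Tame elements

We turn to Proposition 7. By [Sca] and [AvdDvdH, Chs. 6–8], $\mathbb K_0$ has a monotone extension $\mathbb K$ as above, in which every value is the value of a constant, and in which the differential Hensel lemma holds:

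*If $Q\in O\{Y\}$, $u\in O$, $|Q(u)|<1$, and the linearization of $Q$ at $u$ has a unit coefficient, then $Q$ has a zero $u_1$ with $|u_1-u|\le|Q(u)|$.*

Let $\mathcal T$ be the union of the finitely generated $\partial$-stable subrings of $O$. We call its elements *tame*. It is a differential ring, it contains the integral constants, and it is closed under inversion of units of $O$.

If $y$ is tame and $c\ne0$ is a constant with $|y|\le|c|$, then $y/c$ is tame. Indeed, in a finitely generated $\partial$-stable ring containing $y$, the ideal $(y,\partial y,\dots)$ is generated by finitely many $\partial^jy$, and it suffices to adjoin the corresponding $\partial^jy/c$. Hence $K=\operatorname{Frac}\mathcal T$ satisfies $K\cap O=\mathcal T$.

A zero in $O$ of some $Q\in\mathcal T\{Y\}$ is tame if the separant of $Q$ is a unit there. In particular $K$ is henselian with algebraically closed residue field. Its value group is divisible, so $K$ is algebraically closed.

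Put $F'=FK$ and define $I_y$ relative to $K$. We must prove that $F'=K$.

For $y\in F'$, let $\mathscr L_y\in F'[\partial]$ be the monic operator of least order annihilating $dy\in\Omega_{F'/K}$. This differential module is a quotient of $\Omega_{F/k}\otimes F'$, so by hypothesis it becomes trivial over $\mathbb K$. Thus $\mathscr L_y$ is a product of factors $\partial-\partial w/w$, and *its coefficients lie in $O$*.

### 8.3. Two approximation steps

**(a)** *Let $\mathfrak p$ be a prime ideal of $O$ and $u\in F'\cap O$. If $\mathfrak p=\mathfrak m$, or if $I_u\subset\mathfrak p$, then $u\in\mathcal T+\mathfrak p$.*

Reduce modulo $\mathfrak p$, and lift a minimal differential polynomial of $\bar u$ over $\operatorname{Frac}(\mathcal T/\mathfrak p\cap\mathcal T)$ to $Q\in\mathcal T\{Y\}$ of the same order $r$. Then $Q(u)\in\mathfrak p$, and the separant $S$ of $Q$ at $u$ is not in $\mathfrak p$. If $\mathfrak p=\mathfrak m$, Hensel's lemma concludes.

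Otherwise, note that $u,\dots,\partial^{r-1}u$ are algebraically independent modulo $\mathfrak p$. By Lemma 20(i), applied to the valuation ring $O_{\mathfrak p}$, the partial derivatives with respect to their residues lift to $F'$. So $\overline{\mathscr L_u}$ annihilates $d\bar u$, and the reduced linearization of $Q$ is a right factor of $\overline{\mathscr L_u}$. Since $\mathscr L_u$ is monic and integral, Gauss's lemma for operators shows that all coefficients of the linearization of $Q$ have absolute value $\le|S|$.

Choose constants $S_0$ and $c\notin\mathfrak p$ with $|c|<|S_0|=|S|$. As $c\notin I_u$, there is $a\in\mathcal T$ with $|u-a|<|c|$. The polynomial $Q(a+cY)/(cS_0)$ lies in $\mathcal T\{Y\}$. At $(u-a)/c$ its value lies in $\mathfrak p$ and its separant is a unit. Hensel's lemma gives a tame zero congruent to $(u-a)/c$ modulo $\mathfrak p$, which proves (a).

**(b)** *If the coefficients of $\mathscr L_y$ lie in $\mathcal T+\epsilon O$, with $\epsilon\in O$, then $I_y=\epsilon I_y$.*

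Take a monic $\mathscr L\in\mathcal T[\partial]$ congruent to $\mathscr L_y$ modulo $\epsilon$. Then $d(\mathscr Ly)=(\mathscr L-\mathscr L_y)(dy)$. Since $I_{\partial^jy}\subset I_y$, Lemma 20(ii) gives $I_{\mathscr Ly}\subset\epsilon I_y$.

Conversely, for $b\in K$ solve $\mathscr Lw=\mathscr Ly-b$ with $|w|\le|\mathscr Ly-b|$. The element $y-w$ satisfies $\mathscr L(y-w)=b$, so it lies in $K$. Hence $I_y\subset I_{\mathscr Ly}$, which proves (b).

### 8.4. Completion of the proof

If $I_y\ne0$, then $\mathfrak p_y=\{\epsilon\in O:\epsilon I_y\ne I_y\}$ is a prime ideal. Elements $y_i$ with distinct primes have linearly independent differentials. Indeed, in a relation $\sum\alpha_i\,dy_i=0$ with all $\alpha_i\ne0$, the modules $\alpha_iI_{y_i}$ are distinct and totally ordered. By Lemma 20(ii) the largest would lie in the sum of the others, which is impossible. So only finitely many primes $\mathfrak p_y$ occur.

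Suppose that some $I_y$ is non-zero, and choose $y$ with $\mathfrak p=\mathfrak p_y$ largest. Let $u\in F'\cap O$. By (a), applied with the prime $\mathfrak m$, we have $I_u\subset\mathfrak m$. Moreover, $I_u$ is divisible by every element of $O\setminus\mathfrak p$. Hence $I_u\subset\mathfrak p$, and $u\in\mathcal T+\mathfrak p$ by (a).

Apply this to the coefficients of $\mathscr L_y$. By (b), $I_y=\epsilon I_y$ for some $\epsilon\in\mathfrak p_y$, a contradiction.

So all $I_y$ vanish, and (a) with $\mathfrak p=0$ gives $F'\cap O\subset\mathcal T$. ∎

## 9. Appendix B: Proof of Proposition 14

Suppose that infinitely many distinct transverse valuations $\nu_i$ are not divisors on the given model. They are centred in the singular locus of the model or of the foliation, because near a regular point the leaves through a subvariety of codimension $\ge2$ do not fill an open set. So there is $h\in E^\times$ with $\nu_i(h)>0$ for almost all $i$, in the sense of a non-principal ultrafilter.

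Normalize $\nu_i(h)=1$, and rescale $\partial$ so that $\partial h=h$. Let $n=\operatorname{tr.deg}E$. By the flow-box theorem, $(E,\nu_i)$ embeds in a field $\kappa_i((h^{1/m_i}))$ with $\partial=h\,d/dh$ and $\operatorname{tr.deg}\kappa_i=n-1$. In particular, $\partial g/g$ has residue $\nu_i(g)$.

The derivation $\partial$ and the derivations of $\kappa_i$ commute with $\partial$. So, as in §8.2, the minimal monic operator $\mathscr L_a$ annihilating $da\in\Omega_{E/\mathbb C}$ has $\nu_i$-integral coefficients. Let $O^*$ be the valuation ring of elements that are $\nu_i$-integral for almost all $i$.

*Step 1. If $a\in E$ has a residue $a_i\in\mathbb C$ at almost all $\nu_i$, then almost all the $a_i$ are equal.*

We may assume that $a\notin\mathbb C$. The solutions of $\mathscr L_a$ are spanned by the images of $a$ under the derivations just mentioned. These have positive valuation, so the reduction of $\mathscr L_a$ has only positive roots. Hence the constant coefficient $c_0$ of $\mathscr L_a=\sum c_j\partial^j$ is a unit of $O^*$.

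If the $a_i$ are not almost all equal, the residue of $a$ for $O^*$ is transcendental over $\mathbb C$. Lemma 20 then gives a monotone derivation with $Da=1$. But $\partial^ja$ lies in the maximal ideal for $j\ge1$, so $c_0=-\sum_{j\ge1}c_jD(\partial^ja)$ is not a unit. This is a contradiction.

*Step 2. The limit valuation.*

Apply Step 1 to $\partial g/g$. It shows that $\nu_i(g)$ takes one value $\nu(g)\in\mathbb Q$ for almost all $i$. Thus $\nu$ is a valuation with ring $O^*$, and $\partial g/g$ has residue $\nu(g)$.

For a rational $n$-form $\omega\ne0$, the residue of $(\operatorname{Lie}_\partial\omega)/\omega$ at $\nu_i$ is the order of $\omega$ as a logarithmic form. By Step 1, it takes one value $A(\omega)$ for almost all $i$. We have
$$A(g\omega)=\nu(g)+A(\omega),\qquad A(d\log g_1\wedge\dots\wedge d\log g_n)\ge0 .$$
For a transcendence basis $(g_j)$ and $D_j=g_j\,\partial/\partial g_j$, it follows that $\nu(D_jg/g)$ is bounded below independently of $g$. So $(E,\nu)$ has $n$ independent monotone derivations.

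*Step 3. The valuation $\nu$ is divisorial.*

Let $\mathbb K$ be a maximal immediate extension of $(\overline E,\nu)$, and extend $\partial$ monotonically to it. The residue of $\partial g/g$ is still $\nu(g)$. By spherical completeness, $\partial$ maps the maximal ideal onto itself. So $\kappa=\ker\partial$ is a coefficient field.

Let $K$ be the algebraic closure of $\kappa(h)$. The ring $\kappa[h^{\mathbb Q}]$ is dense in $K$. By Lemma 21, it suffices to show that $E$ lies in the completion of $K$, since then $\operatorname{tr.deg}\kappa\ge n-1$.

Let $y\in E$, and suppose that $\gamma=\sup_{a\in K}\nu(y-a)$ is finite. It is not attained, because $\mathbb K/K$ is immediate. Let $P\in\kappa[X]$ be the reduction of $\mathscr L_y$. The first half of the argument in §8.3(b) gives $b\in\kappa[h^{\mathbb Q}]$ with $\nu(P(\partial)y-b)>\gamma$.

Choose $a\in\kappa[h^{\mathbb Q}]$ such that $P$ has no root in the interval $J=[\nu(y-a),\gamma)$. Then $P(\partial)$ preserves valuations in $J$. Dividing term by term, we find $a_1\in\kappa[h^{\mathbb Q}]$, with exponents in $J$, such that $\nu(b-P(\partial)(a+a_1))\ge\gamma$. Now $w=y-a-a_1$ has valuation in $J$, whereas $\nu(P(\partial)w)\ge\gamma$. This is a contradiction.

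*Step 4. Conclusion.*

Take $g_1=h$, and units $g_2,\dots,g_n$ whose residues at $\nu$ are algebraically independent. The corresponding $D_j$ are monotone. For $\omega=\bigwedge d\log g_j$, the function
$$\frac{\operatorname{Lie}_\partial\omega}{\omega}=\sum_jD_j\Big(\frac{\partial g_j}{g_j}\Big)$$
therefore has residue $0$, so $A(\omega)=0$.

This means that the residues of $g_2,\dots,g_n$ at $\nu_i$ are algebraically independent for almost all $i$. All these $\nu_i$ restrict to the same valuation of $\mathbb C(g_1,\dots,g_n)$. That valuation has only finitely many extensions to $E$, a contradiction. ∎
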